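\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,tikz-cd,fullpage}

\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}\newcommand{\cK}{\mathcal K}\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}\newcommand{\fS}{\mathfrak S}\newcommand{\bfC}{\mathbf C}
\newcommand{\bC}{\mathbb C}\newcommand{\bP}{\mathbb P}\newcommand{\Z}{\mathbb Z}
\newcommand{\rB}{\mathrm B}\newcommand{\rW}{\mathrm W}\newcommand{\tW}{\widetilde{\mathrm W}}
\newcommand{\one}{\mathbf 1}\newcommand{\oK}{\overline{\mathcal K}}
\newcommand{\Vect}{\mathbf{Vect}}\newcommand{\SVect}{\mathbf{SVect}}\newcommand{\Rep}{\mathbf{Rep}}
\newcommand{\Met}{\mathscr Met}\newcommand{\Lag}{\mathscr Lag}\newcommand{\sT}{\mathscr T}
\newcommand{\sW}{s\mathcal W}
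\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fun}{Fun}\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\colim}{colim}\DeclareMathOperator{\fib}{fib}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}

\title{The Classification of Fusion $n$-Categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify fusion $n$-categories, which describe finite non-invertible symmetries in $n+1$ spacetime dimensions, for every $n\geq 3$. The data consist of a map between two twisted forms of finite homotopy types, a finite abelian group with a nondegenerate quadratic cocycle, a Lagrangian subgroup when $n$ is odd, and cohomological data. It follows that, for even $n\geq 4$, every fusion $n$-category is group-theoretical after a finite extension of scalars. We also classify the gapped phases and fiber functors of all these symmetries, and determine which finite symmetries in (3+1)d admit a gapped phase with a unique vacuum.
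\end{abstract}

\maketitle

\section{Introduction}

The finite symmetries of a quantum field theory in $n+1$ spacetime dimensions, invertible or not, are described by fusion $n$-categories. For $n=1$ these are as varied as quantum groups and subfactors, and no classification is in sight. For $n=2$ they were classified in \cite{DHJ} by finite groups, cohomology, and one ingredient that remains wild: a nondegenerate braided fusion 1-category.

For $n\geq 3$, the literature treats particular families. Fusion 3-categories with trivial center, that is, (3+1)d topological orders, were classified in \cite{LKW,LW,JF}, and (4+1)d topological orders were studied up to Morita equivalence in \cite{JFY2}. Fusion 3-categories of duality defects were constructed in \cite{BDSY}. D\'ecoppet and Yu \cite{DY} classified (3+1)d topological orders enriched by a finite group $G$, as well as the boundary conditions of the (4+1)d SymTFT $\cZ(3\Vect_G)$. They point to general higher dimensional SymTFTs and their boundary conditions as the next thing that needs to be understood.

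One reason to want such an understanding is that a symmetry restricts the gapped phases to which a theory can flow. For group symmetries, these restrictions are studied in \cite{WWW,CO,DYY}, and for duality defects in (3+1)d in \cite{ACL,CHZ,ABCGR}. To treat an arbitrary finite symmetry, one first has to know what the symmetries are.

In this paper we classify fusion $n$-categories and their module categories for all $n\geq 3$. We de-equivariantize all operators below the middle dimension, first in the SymTFT and then on its boundary. A duality shows that what remains is determined by the operators of middle dimension, and these are governed by a quadratic form on a finite abelian group. Exotic low dimensional categories survive only in the coefficients of a cohomology theory.

\subsection*{Notation}

We work over $\bC$. We write $\Omega$ for endomorphisms of the unit, and $\Sigma$ for the condensation completed delooping, which is denoted $\mathbf{Mod}$ in \cite{DY}.

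A \emph{base of level $k\geq 1$} is a symmetric multifusion $k$-category $\cR$. It determines symmetric multifusion $d$-categories $\cR_d$ for all $d$, namely $\Sigma^{d-k}\cR$ for $d\geq k$ and $\Omega^{k-d}\cR$ for $d\leq k$. The spaces of invertible objects $\rW_d(\cR):=\cR_d^\times$ form a spectrum. For $\cR=\SVect$, this spectrum extends supercohomology and the theory $\mathrm{SW}$ of \cite{DY}.

If $\cR$ is fusion, its \emph{group} is the finite group $G$ such that $\Rep(G)$ is the maximal Tannakian subcategory of $\cR_1$. We call $\cR$ \emph{simply connected} if $G$ is trivial, that is, if $\cR_1$ is $\Vect$ or $\SVect$ \cite{Del}. In general, $\cR$ is the $G$-equivariantization of a simply connected base $\widetilde\cR$.

\begin{defn}\label{def:metric}
Let $\cR$ be a fusion base with group $G$. Let $A$ be a finite $G$-module, and $s:\rB^mA\to\rW_{2m}(\widetilde\cR)$ a $G$-equivariant pointed map. The map $s(u+v)-s(u)-s(v)$ on $\rB^mA\wedge\rB^mA$ amounts to a $(-1)^m$-symmetric form $b_s:A\otimes A\to\bC^\times$. We call $(A,s)$ a \emph{metric group of degree $m$} over $\cR$ if $b_s$ is nondegenerate. Its \emph{Gauss sum} is $\gamma(s):=\colim s\in\cR_{2m}$. A \emph{Lagrangian} is a submodule $L\subseteq A$ with $|L|^2=|A|$, together with an equivariant pointed nullhomotopy $t$ of $s|_{\rB^mL}$. We write $\Met(\cR)$ for the space of metric groups, and $\Lag(\cR)$ for the space of metric groups with a Lagrangian.
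\end{defn}

In the degrees that concern us, we show that $\gamma(s)$ is invertible and that a Lagrangian trivializes it.

\subsection{Results}

Fix $n\geq 3$, and set $k=\lfloor n/2\rfloor$ and $m=\lceil n/2\rceil+1$. Below, $\cE$ and $\cF$ are symmetric fusion $k$-categories, maps between them are symmetric monoidal, and metric groups have degree $m$. A functor is \emph{dominant} if its image meets every connected component.

\subsubsection{The Classification}

\begin{mainthm}\label{thm:A}
The space of fusion $n$-categories is equivalent to the space of the following data.
\begin{itemize}
\item For $n$ even:
\begin{itemize}
\item \emph{Bulk data}: a symmetric fusion $k$-category $\cE$ and a point $\alpha\in\rW_{n+2}(\cE)$;
\item \emph{Boundary data}: a dominant map $\cE\to\cF$, a metric group $(A,s)$ over $\cF$, and an equivalence $\gamma(s)\simeq\alpha$ over $\cF$.
\end{itemize}
\item For $n$ odd:
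\begin{itemize}
\item \emph{Bulk data}: a symmetric fusion $k$-category $\cE$, a metric group $(A,s)$ over $\cE$, and a trivialization of $\gamma(s)\in\rW_{n+3}(\cE)$;
\item \emph{Boundary data}: a map $\cE\to\cF$, a Lagrangian of $(A,s)$ over $\c F$, and a homotopy between the two resulting trivializations of $\gamma(s)$ over $\cF$.
\end{itemize}
\end{itemize}
The bulk data classify fusion $n$-categories up to Morita equivalence. The indecomposable separable module $n$-categories over a given fusion $n$-category are classified by all choices of boundary data for its bulk data.
\end{mainthm}

The categories $\cE$ and $\cF$ are twisted forms of finite homotopy types, just as $\SVect$ is a twisted form of $\Rep(\Z/2)$. After an extension of scalars, the data therefore become homotopy theoretic.

\begin{mainthm}\label{thm:B}
For every fusion $n$-category $\bfC$, there is a symmetric fusion $k$-category $\cK$ such that the data of $\bfC\boxtimes\cK_n$ amount to a map $Y\to X$ of connected $\pi$-finite $k$-types together with a commutative square
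\[
\begin{tikzcd}[sep=small]
Y\arrow[r]\arrow[d]&\Met(\cK)\arrow[d,"\gamma"]\\ X\arrow[r]&\rW_{n+2}(\cK)
\end{tikzcd}\ \ (n\text{ even}),\qquad\qquad
\begin{tikzcd}[sep=small]
Y\arrow[r]\arrow[d]&\Lag(\cK)\arrow[d]\\ X\arrow[r]&\fib(\gamma)
\end{tikzcd}\ \ (n\text{ odd}).
\]
If $n$ is even, then $\bfC\boxtimes\cK_n$ is Morita equivalent to a twisted group algebra over $\cK_n$ of a finite higher group.
\end{mainthm}

Physically, in odd spacetime dimensions five and higher, every finite symmetry is obtained by gauging from an invertible one, once higher analogues of fermions are allowed. In even dimensions four and higher, the only further ingredient is a finite group of dualities acting on $A$.

\subsubsection{Gapped Phases and Anomalies}

A \emph{gapped phase} with symmetry $\bfC$ is an indecomposable separable $\bfC$-module $n$-category, and its \emph{vacua} are its connected components. We mark its boundary data with primes. We write $G$, $H$, $H'$ for the groups of $\cE$, $\cF$, $\cF'$. Double cosets are formed using the homomorphisms $H\to G\leftarrow H'$.

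\begin{mainthm}\label{thm:C}
A gapped phase has $|H\backslash G/H'|$ vacua. Its underlying $n$-category is invertible if and only if $\cF\boxtimes_\cE\cF'\simeq k\Vect$ and, moreover, $A=A'=0$ for $n$ even, or $L\cap L'=0$ for $n$ odd. In particular, $\bfC$ admits a fiber functor if and only if such boundary data exist.
\end{mainthm}

In (3+1)d we can also decide when a symmetric gapped phase exists at all. Let $\sW$ denote the super-Witt group.

\begin{mainthm}\label{thm:D}
Let $\bfC$ be a fusion 3-category. Every subgroup $M\subseteq A$ with $M=M^\perp$ determines a homomorphism $w_M$ from its stabilizer in $G$ to $\sW$. The least number of vacua of a gapped phase with symmetry $\bfC$ is
\[\min_{M=M^\perp}\ \big|H\backslash G/\ker w_M\big|.\]
\end{mainthm}

\begin{rem}
For $H$ and $A$ trivial, Theorem \ref{thm:D} says that an anomaly in $\mathrm{SW}^5(\rB G)$ is carried by a phase with a unique vacuum exactly when its super-Witt layer $G\to\sW$ vanishes. This addresses a question in \cite[\S4.4]{DY}; compare \cite{DYY}. For $H$ trivial and $G=\Z/4$ acting on $A=\Z[i]/N$ through $i$, an invariant $M$ exists exactly when $N$ is a sum of two squares. This is the arithmetic condition found in \cite{ACL}.
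\end{rem}

\begin{rem}
The shape of Theorem \ref{thm:A} is modeled on \cite{DHJ}, and Theorem \ref{thm:C} on \cite{Ost}. Removing low dimensional operators is the strategy of \cite{LKW,JF,JFY2,DY}, and its extension to higher dimensions is discussed at the end of \cite{JF}. Categorified Gauss sums appear in \cite{FHLT}. Johnson-Freyd and Reutter have announced a program that includes higher $S$-matrices and an algebraic closure of $n\Vect$ \cite{JFR}, and they have described high dimensional TQFTs in lectures in terms of finite gauge theory. Propositions \ref{prop:duality} and \ref{prop:split} are versions of statements from that program, and the bulk half of Theorem \ref{thm:A} is close to it. We claim no priority for those ideas, but we prove what we need.
\end{rem}

\begin{rem}
Like \cite{DY}, we use the theory of fusion $n$-categories developed in \cite{GJF,JF,KZ1,KZ2}. Those papers do not fix a model of weak $n$-categories, and they assume a theory of colimits for them. Our results rest on the same assumption. What we take from that theory is listed in \S\ref{sub:separable}.
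\end{rem}

\section{Preliminaries}

\subsection{Separable Higher Categories}\label{sub:separable}

Linear higher categories are additive and condensation complete, and functors between them are linear. For an object $y$ of a $d$-category, we set $\Omega_y=\End(y)$ and
\[\cO_j(y):=\Omega_y^{d-j},\qquad 0\leq j<d.\]
This is the $E_{d-j}$-monoidal $j$-category of $j$-dimensional operators on $y$. The first four statements below are from \cite{GJF}, \cite[\S II]{JF}, and \cite[\S\S2--3]{KZ1}, and the last is from \cite[\S5]{KZ2}.

\begin{enumerate}
\item[(S1)] The functor $\Omega$ from pointed $d$-categories to monoidal $(d-1)$-categories has a fully faithful left adjoint $\Sigma$. Both are symmetric monoidal for $\boxtimes$. Condensates of dualizable objects are dualizable.
\item[(S2)] The category $(d+1)\Vect=\Sigma^{d+1}\bC$ is a full subcategory of the category of all $d$-categories. Its objects are called \emph{separable}. The category $d\Vect$ is separable, as are the Hom-categories of a separable category. In a separable $d$-category, all $i$-morphisms with $0<i<d$ have both adjoints.
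\item[(S3)] Each object $y$ of a separable $d$-category $\cY$ is a finite sum of simple objects. For $d\geq 2$, its summands correspond to the idempotents of $\cO_0(y)$, which is a finite product of copies of $\bC$. A nonzero morphism to a simple object extends to a condensation. The category $\cY$ is the sum of a finite set $\pi_0\cY$ of \emph{components}, and two simple objects lie in the same component if and only if a nonzero morphism joins them. The functor $\Sigma\Omega_y\to\cY$ is an equivalence onto the sum of the components that $y$ meets.
\item[(S4)] A monoidal $n$-category $\bfC$ is \emph{multifusion} if $\Sigma\bfC$ is separable, and \emph{fusion} if its unit is also simple. Then $\Hom(x,-)$, with $x$ the base point, identifies $\Sigma\bfC$ with the category of separable right $\bfC$-modules. If $\bfC$ is multifusion and $E_r$-monoidal, then $\Sigma^r\bfC$ is separable.
\item[(S5)] The free linear $d$-category $d\Vect[X]$ on a $\pi$-finite space $X$ is separable. Hence limits and colimits indexed by $X$ exist in linear $d$-categories, and all functors preserve them.
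\end{enumerate}

Thus a fusion $n$-category is the same as a pair $(\cX,x)$, where $\cX$ is a simple object of $(n+2)\Vect$ and $x$ is a simple object of $\cX$. We think of $\cX$ as the SymTFT and of $x$ as its boundary condition. Morita equivalence means equivalence of $\cX$, and gapped phases are simple objects $y$ of $\cX$, with underlying $n$-category $\Hom(x,y)$.

\subsection{Bases}

Let $\cR$ be a base of level $k$, and let $d\geq k$. By (S4), $\cR_{d+1}$ is the category of separable $\cR_d$-modules, with unit $\one=\cR_d$. An object $y$ of such a module $\cY$ is the same as a 1-morphism $y:\one\to\cY$. The operators $\cO_j(\cY)$ are computed in $\cR_{d+1}$. We write $\cY_{\cR'}$ for the base change along a map $\cR\to\cR'$.

Since $\Sigma$ and $\Omega$ are symmetric monoidal, their adjunction persists $\cR$-linearly. For $k\leq j<d$, the category $\cO_j(y)$ is an $E_{d-j}$-algebra in $\cR_{j+1}$, and pointed $\cR$-linear functors $\Sigma^{d-j}\fS\to\cY$ correspond to $E_{d-j}$-algebra maps $\fS\to\cO_j(y)$. For $d>k$ we have $\Omega_y=y^R\circ y$ in $\cR_d$, so $\cO_j(y)$ commutes with base change.

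\begin{defn}
Let $j\geq k$. The object $y$ is \emph{$j$-reduced} if the unit $u:\cR_j\to\cO_j(y)$ is fully faithful. This applies in particular to objects of $\cR_d$.
\end{defn}

The condition says that $\one\to u^Ru$ is invertible, so it is preserved by base change. For $j>k$, we have $\cR_j=\Sigma\cR_{j-1}$, and the condition says that $\cR_{j-1}\to\cO_{j-1}(y)$ is an equivalence.

\begin{lem}\label{lem:selfdual}
Let $\phi:\cR\to\cR'$ be a map of bases and $\cY\in\cR_{d+1}$. Then $\cY_{\cR'}\simeq\Fun_{\cR}(\cR'_d,\cY)$ as $\cR'_d$-modules, and evaluation at the unit corresponds to $\phi^R:\cY_{\cR'}\to\cY$. Moreover, $\phi^R\simeq\phi^L(\omega\otimes-)$ for an invertible $\omega\in\cR'_d$.
\end{lem}
\begin{proof}
For $a\in\cR'_d$, the right adjoint of $a^\vee:\one\to\cR'_d$ in $\cR_{d+1}$ is $\phi^R(a\otimes-)$. Taking duals and taking adjoints are both anti-equivalences. Hence $a\mapsto\phi^R(a\otimes-)$ is an equivalence of $\cR'_d$-modules $\cR'_d\simeq\Fun_\cR(\cR'_d,\one)$. Since $\cR'_d$ is dualizable in $\cR_{d+1}$, tensoring with $\cY$ gives the first claim. The same argument applies to $\phi^L$, and the two equivalences differ by an invertible object of $\cR'_d$.
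\end{proof}

\begin{lem}\label{lem:affine}
Let $\cR$ be a fusion base and $X$ a connected $\pi$-finite $k$-type. Then $\cR^X:=\Fun(X,\cR)$ is a fusion base, and $(\cR^X)_d\simeq\Fun(X,\cR_d)$ for all $d$.
\end{lem}
\begin{proof}
Let $d>k$. The base point generates $d\Vect[X]$, and its algebra $\cO_0$ is $\bC[\pi_dX]=\bC$. So $d\Vect[X]$ is connected. Hence $\Fun(X,\cR_d)=d\Vect[X]^\vee\boxtimes\cR_d$ is separable and connected, and by (S3) it equals $\Sigma\Fun(X,\cR_{d-1})$.
\end{proof}

For $X=\rB G$, this identifies modules over $d\Rep(G)$ with categories with a $G$-action. If $\cR$ is a fusion base with group $G$, then $\widetilde\cR:=\cR\boxtimes_{k\Rep(G)}k\Vect$ is therefore a simply connected base, and
\begin{equation}\label{eq:cover}
\cR_d\simeq(\widetilde\cR_d)^{hG}.
\end{equation}
Invertibility of objects and morphisms, and hence the property of being $j$-reduced, can be checked over $\widetilde\cR$.

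\subsection{Operators on Composite Defects}

For a pointed functor $F$ with a right adjoint, we write $\eta(F)$ for the unit of the adjunction evaluated at the base point. The next lemma extends an argument of \cite{JFY1} to all dimensions.

\begin{lem}\label{lem:composite}
Let $f:a\to b$ and $g:b\to c$ be 1-morphisms in an $N$-category with all adjoints, and let $1\leq i\leq N-2$. Consider the whiskering functors
\[
\begin{tikzcd}[sep=small]
\cO_i(b)\arrow[r,"p"]\arrow[d,"q"']&\cO_i(g)\arrow[d,"q'"]\\
\cO_i(f)\arrow[r,"p'"']&\cO_i(gf).
\end{tikzcd}
\]
\begin{enumerate}
\item We have $\eta(p')\simeq q(\eta(p))$. Thus $\cO_{i-1}(gf)\simeq\Hom(\one,qp^R\one)$, and $\Omega p'\simeq\Hom(\one,q(\eta(p)))$.
\item If $p$ is fully faithful, then so is $p'$. If $q$ is fully faithful, then so is $q'$.
\item If $g=x^R$, then $p$ is equivalent, as a pointed functor, to $\cO_i(b)\to\cO_i(x)$.
\end{enumerate}
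\end{lem}
\begin{proof}
Let $F$ be a pointed functor with a right adjoint, and let $z$ be the base point of its source. Under the equivalence $\End(Fz)\simeq\Hom(z,F^RFz)$, the functor $\Omega F$ becomes $\eta(F)\circ-$. So $\Omega F$ has a right adjoint, and $\eta(\Omega F)$ is the unit of $\eta(F)\dashv\eta(F)^R$.

Apply this to $F_f=g\circ-$, based at $f$. The unit $\eta(F_f)$ is $\eta(F_{\mathrm{id}})$ whiskered by $f$. Whiskering preserves adjunctions, so by induction the same holds for $\eta(\Omega^lF_f)$ and $\eta(\Omega^lF_{\mathrm{id}})$. The case $l=N-1-i$ is (1).

A monoidal functor $F$ between categories with duals is fully faithful if and only if $\eta(F)$ is invertible, because $\Hom(v,v')\simeq\Hom(v'^\vee\otimes v,\one)$. This gives the first half of (2). The second half follows by reversing 1-morphisms.

For (3), let $\epsilon:xx^R\to\mathrm{id}_b$ be the counit. Under $\End(x)\simeq\Hom(xx^R,\mathrm{id}_b)\simeq\End(x^R)$, both whiskering functors out of $\End(\mathrm{id}_b)$ become $\psi\mapsto\psi\circ\epsilon$.
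\end{proof}

The following duality is a relative form of the principle of remote detectability, as formulated in \cite[\S IV]{JF}.

\begin{prop}\label{prop:duality}
Let $\cR$ be a base of level $k$, and let $x$ be an object of $\cX\in\cR_{d+1}$. Suppose that $i+j=d-1$, with $i\geq1$ and $j\geq k$. Then $\Sigma^{d-j}\cO_j(x)\to\cX$ is an equivalence if and only if $\cO_i(\cX)\to\cO_i(x)$ is fully faithful.
\end{prop}
\begin{proof}
Call a 1-morphism $x:a\to b$ in a separable category \emph{$i$-dense} if $q:\cO_i(b)\to\cO_i(x)$ is fully faithful. For $i=0$ we ask that $q$ be injective, which means that $x$ has a nonzero component in every summand of $b$. Let $e:\mathrm{id}_a\to x^Rx$ be the unit. We claim that, for $i\geq1$,
\[x\text{ is $i$-dense}\iff x\text{ is $0$-dense and $e$ is $(i-1)$-dense}.\]

Apply Lemma \ref{lem:composite} with $f=x$ and $g=x^R$, so that $p\simeq q$. The composite
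\[\cO_{i-1}(x)\xrightarrow{\ \Omega p'\ }\cO_{i-1}(x^Rx)\longrightarrow\cO_{i-1}(e)\]
is an equivalence, since it is obtained by looping $\End(x)\simeq\Hom(\mathrm{id}_a,x^Rx)$. The second map is thus essentially surjective. Hence $e$ is $(i-1)$-dense if and only if
\[\Omega p'\simeq\Hom(\one,q(\eta(q)))\simeq\Hom(q^L\one,\eta(q))\]
is an equivalence. If $x$ is $i$-dense, this holds because $\eta(q)$ is invertible, and $x$ is $0$-dense by looping.

For the converse, a simple object $v$ lies in a component that meets $q^R\one$ if and only if $\Hom(qv,\one)\neq0$. This is equivalent to $\Hom(\one,qv)\neq0$, so $q^R\one$ and $q^L\one$ meet the same components. If $x$ is $0$-dense, these include the components that $\one$ meets. On these components, $\Hom(q^L\one,-)$ is conservative by (S3) and (S4). So $\eta(q):\one\to q^R\one$ is invertible, which proves the claim.

For $x:\one\to\cX$, the morphism $e$ is the base point of $\Omega_x\in\cR_d$. By induction, $x$ is $i$-dense if and only if the base points of $\cX,\Omega_x,\dots,\Omega^i_x$ are all $0$-dense. These are modules over categories $\cR_l$ with $l>k$. Such an $\cR_l$ is generated by its unit, so the components of its modules are submodules. The condition therefore says that each base point meets every component. By (S3), this means that $\cX=\Sigma^{i+1}\Omega_x^{i+1}$.
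\end{proof}

\begin{cor}\label{cor:invertible}
Let $j\geq k$. An object $\cX$ of $\cR_{2j+2}$ is invertible if and only if $\cR_j\to\cO_j(\cX)$ is an equivalence.
\end{cor}
\begin{proof}
The condition is clearly necessary. If it holds, then $\cR_{j+1}\to\cO_{j+1}(\cX)$ is fully faithful. By Proposition \ref{prop:duality}, the pointed module $(\cR_{2j+2},\cX)$ is equivalent to $\Sigma^{j+2}\cR_j=(\cR_{2j+2},\one)$. So $\cX$ is invertible.
\end{proof}

\subsection{Twisted Group Algebras}

We abbreviate $\rW_d=\rW_d(\cR)$. For an $\cR$-linear $d$-category $\cY$, let $\bP(\cY)$ be the space of pairs $(U,u)$, where $U\in\rW_{d+1}$ and $u:U\to\cY$. An object $y$ provides the base point $(\one,y)$. A loop there is an object $U\in\rW_d$ with an equivalence $y\circ U\simeq y$. By adjunction, this is an invertible point of the monoid $\bP(\Omega_y)$. Iterating, for $d-r\geq k$ we get
\begin{equation}\label{eq:loopP}
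\Omega^r\bP(\cY)\simeq\bP(\Omega^r_y)^\times.
\end{equation}

Let $X$ be a pointed $(r-1)$-connected $\pi$-finite space, and $s:X\to\rW_{d+1}$ a pointed map. The colimit of $\Omega^rs$ is an $E_r$-algebra, called the \emph{twisted group algebra} of $\Omega^rX$. Algebra maps from it to $\fS$ are $E_r$-lifts of $\Omega^rs$ to $\bP(\fS)$ \cite{AB}. On the other hand, pointed functors $\colim s\to\cY$ are pointed lifts of $s$ to $\bP(\cY)$. By \eqref{eq:loopP}, it follows that
\begin{equation}\label{eq:Thom}
\Sigma^r(\colim\Omega^rs)\simeq\colim s.
\end{equation}
In particular, twisted group algebras are multifusion by (S5). For $X=\rB^rA$ and $j=d-r$, we write $\cR_j[A]^s$ for the twisted group algebra.

\begin{prop}\label{prop:grouplike}
Let $\cR$ be a simply connected fusion base of level $k$. Let $j\geq\max(k,2)$ and $r\geq2$. The assignment $(A,s)\mapsto\cR_j[A]^s$ is an equivalence between the following spaces:
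\begin{itemize}
\item finite abelian groups $A$ with a pointed map $s:\rB^rA\to\rW_{j+r+1}$;
\item $E_r$-algebras $\fS$ in $\cR_{j+1}$ whose objects have duals and whose unit $\cR_j\to\fS$ is fully faithful.
\end{itemize}
\end{prop}
\begin{proof}
Let $g$ be a simple object of such an $\fS$. The functor $\cR_1\to\cO_1(g)$ is a central functor to a fusion 1-category, and we claim that it is fully faithful. This is clear for $\Vect$. For $\SVect$, the odd line cannot be sent to the unit, since a half-braiding on the unit has trivial self-braiding.

By Lemma \ref{lem:composite}(2), applied in the delooping of $\fS$, the functor $\cO_1(f)\to\cO_1(g\otimes f)$ is fully faithful for every $f$. So tensor products of simple objects are simple. Functors preserve condensations, so $\pi_0\fS$ is a commutative monoid. It is a group, because $g\otimes g^\vee$ receives a nonzero morphism from $\one$. Set $A=\pi_0\fS/\pi_0\cR_j$. Then $\fS=\bigoplus_{a\in A}\fS_a$ is faithfully graded, and $\fS_0=\cR_j$.

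As in \cite{ENO}, the multiplication $\fS_a\boxtimes_\cR\fS_{a'}\to\fS_{a+a'}$ is an equivalence. Indeed, for $u,u'\in\fS_a$ the $\cR_j$-valued internal Hom is $[u,u']=u'\otimes u^\vee$. For $v,v'\in\fS_{a'}$, we get
\[[u\otimes v,u'\otimes v']=u'\otimes[v,v']\otimes u^\vee\simeq[u,u']\otimes[v,v']=[u\boxtimes v,u'\boxtimes v'].\]
Pure tensors generate, so the multiplication is fully faithful. It is essentially surjective, because any $w\in\fS_{a+a'}$ is a condensate of $u\otimes(u^\vee\otimes w)$ for $u$ simple.

An $A$-graded $E_r$-algebra is a lax $E_r$-monoidal functor out of $A$. We have shown that $a\mapsto\fS_a$ is strongly monoidal, so it is an $E_r$-map $A\to\rW_{j+1}$, which deloops to $s$. Conversely, the graded pieces of $\cR_j[A]^s$ are invertible, so they are exactly its indecomposable $\cR_j$-module summands. The grading is therefore intrinsic, and the two constructions are mutually inverse.
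\end{proof}

\begin{cor}\label{cor:isfusion}
Let $k\geq2$. A separable symmetric monoidal $k$-category $\cI$ with duals and simple unit is fusion.
\end{cor}
\begin{proof}
The category $\cR=\Omega\cI$ is a fusion base of level $k-1$, with group $G$ say, and $\cR_k\to\cI$ is fully faithful. The base change $\widetilde\cI$ to $\widetilde\cR$ has duals by (S1), so it is fusion by Proposition \ref{prop:grouplike}. Now $\cI=\widetilde\cI^{hG}$ is the category of loops in $(\Sigma\widetilde\cI)^{hG}$, which is separable by (S5).
\end{proof}

The pair $(A,s)$ can be read off from $\bP(\cY)$.

\begin{lem}\label{lem:P}
Let $\cR$, $j$, and $r$ be as in Proposition \ref{prop:grouplike}. Let $y$ be a $j$-reduced object of $\cY\in\cR_{j+r+1}$, with $\cO_j(y)=\cR_j[A]^s$. Then the $(r-1)$-connected cover of $\bP(\cY)$ at $y$ is $\rB^rA$, and its projection to $\rW_{j+r+1}$ is $s$.
\end{lem}
\begin{proof}
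Put $\fS=\cO_j(y)$. If $(U,u)$ is an invertible point of $\bP(\fS)$, then $u$ induces an equivalence $U\otimes\fS\simeq\fS$. So $u$ identifies $U=U\otimes\fS_0$ with an indecomposable summand $\fS_a$. Conversely, each inclusion $\fS_a\to\fS$ is an invertible point. Thus $\bP(\fS)^\times$ is the discrete group $A$, and we conclude by \eqref{eq:loopP}.
\end{proof}

\section{The Classification of Fusion $n$-Categories}

\subsection{(De-)Equivariantization}

The next result removes all the operators that lie in the symmetric range. All bases in it have level $k$.

\begin{prop}\label{prop:ungauge}
Let $\cE$ be a fusion base, and let $\cY\in\cE_{d+1}$ with $d\geq2k+1$. For a map of bases $\phi:\cE\to\cF$ and an object $\tilde y$ of $\cY_\cF$, set $y=\phi^R\tilde y$.
\begin{enumerate}
\item The functor $\cO_k(\tilde y)\to\cO_k(y)$ is fully faithful. It is an equivalence if $d\geq2k+2$.
\item Let $d\geq2k+2$. Then $(\phi,\tilde y)\mapsto y$ is an equivalence from the space of pairs with $\cF$ fusion and $\tilde y$ $(k+1)$-reduced to the space of simple objects of $\cY$.
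\item Let $d=2k+1$ and $k\geq2$. Then the same holds for the space of pairs with $\cF$ fusion, $\phi$ dominant, and $\tilde y$ $k$-reduced.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma \ref{lem:selfdual}, we may view $\tilde y$ as a 1-morphism $\cF_d\to\cY$ in $\cE_{d+1}$, and then $y=\tilde y\circ\phi$. Since $\cF_d=\Sigma^{d-k}\cF$, Proposition \ref{prop:duality} shows that $\cO_{d-k-1}(\cF_d)\to\cO_{d-k-1}(\phi)$ is fully faithful. By Lemma \ref{lem:composite}(2), so is $\cO_{d-k-1}(\tilde y)\to\cO_{d-k-1}(y)$. Looping a fully faithful functor gives an equivalence, and (1) follows.

By the universal property of $\Sigma^{d-k}$, giving $\tilde y$ is the same as giving $y$ together with a map $\cF\to\cO_k(y)$ of $E_{d-k}$-algebras in $\cE_{k+1}$. This map is the composite $\cF\to\cO_k(\tilde y)\to\cO_k(y)$.

Let $d\geq2k+2$. By (1), $\tilde y$ is $(k+1)$-reduced if and only if $\cF\to\cO_k(y)$ is an equivalence. The mapping spaces of $\cE_{k+1}$ are $k$-truncated and $d-k\geq k+2$. Hence $E_{d-k}$-algebras in it are the same as commutative algebras \cite[Corollary 5.1.1.7]{HA}. The category $\cO_k(y)$ is fusion exactly when $y$ is simple. So the space of choices of $(\phi,\tilde y)$ over a simple $y$ is contractible, which proves (2).

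Let $d=2k+1$. Write $\cI\subseteq\cO_k(y)$ for the sum of the components that meet the image of $\cE$. This is an $E_{k+1}$-subalgebra with duals. By (1), the conditions in (3) say that $\cF\to\cO_k(y)$ is an equivalence onto $\cI$, and $\cI$ has simple unit exactly when $y$ is simple. In view of Corollary \ref{cor:isfusion}, it remains to see that dominant $E_{k+1}$-algebras over $\cE$ are the same as dominant commutative algebras.

The pointed modules $\one\to\mathcal M$ in $\cE_{k+1}$ with dominant pointing are closed under tensor product. The space of pointed maps $\mathcal M\to\mathcal M'$ is a fiber of the evaluation map $\Fun_\cE(\mathcal M,\mathcal M')^\simeq\to\mathcal M'^\simeq$ between $k$-types. A nonzero summand of a module functor is nonzero on the base point of $\mathcal M$, so evaluation is injective on $\pi_k$ by (S3). The spaces of pointed maps are therefore $(k-1)$-truncated, and \cite[Corollary 5.1.1.7]{HA} applies to $E_{k+1}$-algebras.
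\end{proof}

\subsection{Metric Groups and their Gauss Sums}

We now determine the reduced objects. Suppose first that $\cR$ is a simply connected fusion base, and write $\tW^*$ for the reduced cohomology theory defined by $\rW(\cR)$. For a finite abelian group $A$ with dual $\widehat A$, and $r\geq2$, we have
\begin{equation}\label{eq:low}
\tW^i(\rB^rA)=0\ \text{ for }i<r,\qquad\tW^r(\rB^rA)=\widehat A,\qquad\tW^{r+1}(\rB^rA)=0.
\end{equation}
The first two statements hold because $\rW_d$ is a $d$-type with $\pi_d=\bC^\times$. For the third, we use the Atiyah--Hirzebruch spectral sequence and $\mathrm H^{r+1}(\rB^rA;\bC^\times)=0$. When $\cR_1=\SVect$ there is one more term, $\mathrm H^r(\rB^rA;\Z/2)$, on which the differential $(-1)^{\mathrm{Sq}^2}$ is injective.

Let $\sT$ be the space of pointed objects $(\cX,x)$ of $\cR_{d+1}$. We may view $\cX$ itself as an object of the unit module $\one\in\cR_{d+2}$, which gives a map $\sT\to\bP(\one)$. A point of its fiber over $\cX$ is an invertible $U$ together with an object of $U^{-1}\otimes\cX$. So there is a map of fiber sequences
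\begin{equation}\label{eq:fiber}
\begin{tikzcd}[sep=small]
\bP(\cX)\arrow[r]\arrow[d]&\sT\arrow[r]\arrow[d]&\bP(\one)\arrow[d]\\
\rW_{d+1}\arrow[r]&*\arrow[r]&\rW_{d+2},
\end{tikzcd}
\end{equation}
in which $\bP(\cX)\to\sT$ sends $(U,u)$ to $(U^{-1}\otimes\cX,u)$. Since $\Sigma^r$ is fully faithful, Proposition \ref{prop:grouplike} identifies the component of $\Sigma^r\cR_j[A]^s$ in $\sT$ with a component of the space of pairs $(A,s)$. At this point, we therefore have
\begin{equation}\label{eq:piT}
\pi_i\sT=\tW^{d+1-i}(\rB^rA)\qquad\text{for }i\geq2.
\end{equation}

\begin{prop}\label{prop:metric}
Let $\cR$ be a fusion base of level $k$, and let $m\geq\max(k+1,3)$. The assignment $(A,s)\mapsto\gamma(s)$ is an equivalence from $\Met(\cR)$ to the space of pairs $(\cX,x)$ with $\cX\in\cR_{2m}$ invertible and $x\in\cX$ $(m-1)$-reduced. In particular, the fiber $\fib(\gamma)$ of $\gamma:\Met(\cR)\to\rW_{2m}(\cR)$ is the space of $(m-1)$-reduced objects of $\cR_{2m-1}$.
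\end{prop}
\begin{proof}
The construction is natural in the base. By \eqref{eq:cover}, we may assume that $\cR$ is simply connected.

If $\cX$ is invertible, then $\cO_{m-1}(\cX)=\cR_{m-1}$. If $x$ is also $(m-1)$-reduced, Proposition \ref{prop:duality} gives $\cX=\Sigma^m\cO_{m-1}(x)$. By Proposition \ref{prop:grouplike} and \eqref{eq:Thom}, it remains to show that, for an arbitrary pointed map $s:\rB^mA\to\rW_{2m}$, the object $\cX=\Sigma^m\cR_{m-1}[A]^s$ is invertible if and only if $b_s$ is nondegenerate.

By Proposition \ref{prop:duality}, the functor $\cO_{m-1}(\cX)\to\cR_{m-1}[A]^s$ is fully faithful. So $\cX$ is $(m-1)$-reduced, and $\cO_{m-1}(\cX)$ is a twisted group algebra of some group $A^0$. By Corollary \ref{cor:invertible}, $\cX$ is invertible if and only if $A^0=0$. Lemma \ref{lem:P} gives $\pi_{m+1}\bP(\one)=A^0$ and $\pi_m\bP(\cX)=A$. Together with \eqref{eq:low} and \eqref{eq:piT}, the top row of \eqref{eq:fiber} yields an exact sequence
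\[0\longrightarrow A^0\longrightarrow A\longrightarrow\pi_m\sT=\widehat A.\]

To identify the last map, let $u\in\rB^mA$. Its image in $\sT$ is $(s(u)^{-1}\otimes\cX,u)$. The space $\bP$ of this pointed object is $\bP(\cX)$ based at $u$, with its projection to $\rW_{2m}$ shifted by $-s(u)$. By Lemma \ref{lem:P}, the pointed object corresponds to the pair $(A,\,s(u+-)-s(u))$. On $\pi_m$, this family induces the adjoint of $b_s$. Hence $A^0$ is the radical of $b_s$.
\end{proof}

\subsection{Lagrangians}

\begin{prop}\label{prop:lagrangian}
Let $\cR$ be a fusion base of level $k$, and let $m=k+2$. Then $\Lag(\cR)$ is equivalent, over $\Met(\cR)$, to the space of pairs $(\cX,x)$ such that $\cX\in\cR_{2m-1}$ and $x\in\cX$ are both $(m-1)$-reduced. In particular, $\Lag(\cR)\to\Met(\cR)$ lifts canonically to $\fib(\gamma)$. If $\cR$ is simply connected, then $\cO_{m-1}(\cX)\to\cO_{m-1}(x)$ induces the projection $A\to A/L$ on grading groups.
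\end{prop}
\begin{proof}
All the constructions below are natural in the base, so we may again assume that $\cR$ is simply connected. Write $\mathscr P$ for the space of pairs in the statement.

Suppose that $x$ is $(m-1)$-reduced. Then the composite $\cR_k\to\cO_k(\cX)\to\cO_k(x)$ is an equivalence. So $\cX$ is $(m-1)$-reduced if and only if the second functor is fully faithful. By Proposition \ref{prop:duality}, this means that $\cX=\Sigma^{m-1}\cO_{m-1}(x)$. By Proposition \ref{prop:grouplike}, $\mathscr P$ is therefore the space of finite abelian groups $E$ with a pointed map $\beta:\rB^{m-1}E\to\rW_{2m-1}$, and $\cX=\colim\beta$.

We first construct $\Phi:\mathscr P\to\Lag(\cR)$. Let $(A,s)$ be the metric group of $\cX$ given by Proposition \ref{prop:metric}. By \eqref{eq:low} and \eqref{eq:piT}, we have $\pi_{m-1}\sT=0$, and the $(m-1)$-connected cover of $\sT$ is $\rB^mL$ with $L=\widehat E$. By Lemma \ref{lem:P}, the top row of \eqref{eq:fiber} gives an exact sequence
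\[0\longrightarrow L\longrightarrow A\longrightarrow E\longrightarrow0,\]
in which $A\to E$ is induced by evaluation at $x$. So $|L|^2=|A|$. The right square of \eqref{eq:fiber} restricts to a square
\begin{equation}\label{eq:square}
\begin{tikzcd}[sep=small]
\rB^mL\arrow[r]\arrow[d]&\rB^mA\arrow[d,"s"]\\ *\arrow[r]&\rW_{2m},
\end{tikzcd}
\end{equation}
which is a nullhomotopy $t$. This defines $\Phi$.

Conversely, a point of $\Lag(\cR)$ is a square of the form \eqref{eq:square}. The induced map of horizontal fibers is a pointed map $\beta:\rB^{m-1}(A/L)\to\rW_{2m-1}$. This defines $\Psi:\Lag(\cR)\to\mathscr P$. By \eqref{eq:fiber} and Lemma \ref{lem:P}, we have $\Psi\Phi\simeq\mathrm{id}$.

It remains to compare $(A,s,L,t)$ with $(A_1,s_1,L_1,t_1)=\Phi\Psi(A,s,L,t)$. For $a\in\rB^mA$, let $F_a$ be the space of points $l\in\rB^mL$ with a path from $a$ to $l$. Each point of $F_a$ gives an equivalence $s(a)\simeq s(l)\simeq\one$. Let $\cX_a$ be the colimit of the resulting map $F_a\to\Hom(s(a),\one)$. Then $a\mapsto(s(a),\cX_a)$ lifts $s$ to $\bP(\one)$, and $\cX_0=\colim\beta$. For $a\in\rB^mL$, the nullhomotopy $t$ makes $\cX_a$ an object of $\cR_{2m-1}$, and the constant path gives it a base point.

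We have thus mapped \eqref{eq:square} naturally to the right square of \eqref{eq:fiber}. Lifting to connected covers gives a natural morphism $(A,s,L,t)\to(A_1,s_1,L_1,t_1)$. The homomorphism $A\to A_1$ preserves the bilinear forms, so it is injective because $b_s$ is nondegenerate. Finally, $|L_1|=|A/L|=|L|$, so $|A_1|=|A|$. The morphism is therefore an equivalence.
\end{proof}

\subsection{The Classification}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Recall that a fusion $n$-category is a pair $(\cX,x)$ of simple objects. We have $n+2\geq2k+2$, so Proposition \ref{prop:ungauge}(2) applies to the module $(n+2)\Vect$ over the trivial base. It shows that $\cX$ is the same as a fusion base $\cE$ together with a $(k+1)$-reduced object of $\cE_{n+2}$. The underlying category of this object is $\cX$, and we denote it by the same letter.

Let $n=2k$. By Corollary \ref{cor:invertible}, the $(k+1)$-reduced objects of $\cE_{2k+2}$ are the invertible ones, which gives the bulk data. By Proposition \ref{prop:ungauge}(3), a simple object of $\cX$ is the same as a dominant map $\cE\to\cF$ together with a $k$-reduced object of $\cX_\cF$. By Proposition \ref{prop:metric} with $m=k+1$, the space of such objects is the fiber of $\gamma:\Met(\cF)\to\rW_{n+2}(\cF)$ over $\cX_\cF$. This gives the boundary data.

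Let $n=2k+1$. By Proposition \ref{prop:metric} with $m=k+2$, the space of $(k+1)$-reduced objects of $\cE_{2k+3}$ is $\fib(\gamma)$, which gives the bulk data. By Proposition \ref{prop:ungauge}(2), a simple object of $\cX$ is the same as a map $\cE\to\cF$ together with a $(k+1)$-reduced object of $\cX_\cF$. The object $\cX_\cF$ is $(k+1)$-reduced by base change. By Proposition \ref{prop:lagrangian}, the space of its $(k+1)$-reduced objects is the fiber of $\Lag(\cF)\to\fib(\gamma)$ over $\cX_\cF$. This gives the boundary data.

In both cases, the bulk data describe $\cX$ and the boundary data describe its simple objects. The last two claims follow from (S4).
\end{proof}

\begin{rem}
The hypothesis $n\geq3$ ensures that the operators of middle dimension have dimension at least two, as Proposition \ref{prop:grouplike} requires. For $n=2$ they are lines. This is why the classification in \cite{DHJ} has a nondegenerate braided fusion 1-category where ours has a metric group.
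\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By Proposition \ref{prop:split}, there are a fusion base $\cK$ and a map $Y\to X$ such that $\cE\boxtimes\cK\to\cF\boxtimes\cK$ is the restriction $\cK^X\to\cK^Y$. Reduced objects remain reduced under base change, so the data of $\bfC\boxtimes\cK_n$ are obtained by base change from those of $\bfC$. By Lemma \ref{lem:affine}, an invertible or reduced object over $\cK^X$ is an $X$-indexed family of such objects over $\cK$, and similarly for $Y$. Propositions \ref{prop:metric} and \ref{prop:lagrangian} now give the squares.

Let $n$ be even. Choose $p\in Y$, with metric group $(A,s)$, and base $X$ at its image. Write the map $X\to\rW_{n+2}(\cK)$ as $\gamma(s)\otimes\alpha_0^{-1}$ with $\alpha_0$ pointed. Then
\[\Sigma(\bfC\boxtimes\cK_n)\simeq\gamma(s)\otimes\lim\nolimits_X\alpha_0^{-1}\simeq\colim s\otimes(\colim\alpha_0)^\vee.\]
By \eqref{eq:Thom}, the two colimits are the deloopings of twisted group algebras of $\rB^{m-1}A$ and $\Omega X$. Dualizing a delooping replaces an algebra by its opposite. So the right side is the delooping of a twisted group algebra of $\rB^{m-1}A\times(\Omega X)^{\mathrm{op}}$.
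\end{proof}

\section{Gapped Phases and Anomalies}

\subsection{Vacua and Fiber Functors}

Let $\bfC$ correspond to $(\cX,x)$, and let $y$ be a simple object of $\cX$. As in the proof of Theorem \ref{thm:A}, we write $x=\phi^R\tilde x$ and $y=\phi'^R\tilde y$, where $\phi:\cE\to\cF$ and $\phi':\cE\to\cF'$.

\begin{proof}[Proof of Theorem \ref{thm:C}]
The number of vacua is the dimension of $\cO_0(x^Ry)$, computed in $(n+1)\Vect$. By construction, the functors $\cO_1(x)\leftarrow\cO_1(\cX)\to\cO_1(y)$ are $\cF_1\leftarrow\cE_1\to\cF'_1$. Lemma \ref{lem:composite} therefore gives $\cO_0(x^Ry)=\Hom_{\cF'_1}(\one,\phi'\phi^R\one)$. By Deligne's theorem, $\phi^R\one\in\Rep(G)$ is the space of functions on the quotient of $G$ by the image of $H$. Its $H'$-invariants have dimension $|H\backslash G/H'|$.

For the second claim, set $\cD=\cF\boxtimes_\cE\cF'$, and base change $\tilde x$ and $\tilde y$ to $\cD$. By Lemma \ref{lem:selfdual},
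\[\Hom_\cX(x,y)\simeq\Hom_{\cX_\cF}(\omega\otimes\tilde x,\phi\phi'^R\tilde y)\simeq\Hom_{\cX_\cD}(\omega\otimes\tilde x,\tilde y).\]
This is the category underlying $\cZ:=\omega^{-1}\otimes\tilde x^R\tilde y\in\cD_{n+1}$. We have $\cO_k(\cX_\cD)=\cD$, and both $\tilde x$ and $\tilde y$ are $k$-reduced. By Lemma \ref{lem:composite} and Proposition \ref{prop:ungauge}(1), the functors
\begin{equation}\label{eq:chain}
\cD\longrightarrow\cO_k(\tilde y)\longrightarrow\cO_k(\cZ)\longrightarrow\cO_k(\Hom(x,y))
\end{equation}
are fully faithful. The same holds with $\tilde x$ in place of $\tilde y$. If $\Hom(x,y)$ is invertible, the last term is $k\Vect$, and so $\cD=k\Vect$. We assume from now on that $\cD=k\Vect$, so that $\Hom(x,y)=\cZ$.

Let $n$ be even. If $\cZ$ is invertible, then \eqref{eq:chain} shows that $\cO_k(\tilde x)$ and $\cO_k(\tilde y)$ are trivial, that is, $A=A'=0$. Conversely, if $A=A'=0$, then $\tilde x,\tilde y:\one\to\cX_\cD$ are equivalences, and $\cZ$ is invertible.

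Let $n$ be odd. Consider $p:\cO_{k+1}(\cX_\cD)\to\cO_{k+1}(\tilde x)$, and the analogous functor $q$ for $\tilde y$. By Proposition \ref{prop:lagrangian}, they induce $A\to A/L$ and $A\to A/L'$ on components. Both restrict to the identity of $(k+1)\Vect$ in degree zero. Hence $p^R\one=\bigoplus_{a\in L}Q_a$, where $Q_a$ is nonzero of degree $a$ and $Q_0=\one$. Lemma \ref{lem:composite} gives
\[\cO_k(\cZ)\simeq\Hom(\one,qp^R\one)\simeq\bigoplus_{a\in L\cap L'}\Hom(\one,qQ_a).\]
Every summand is nonzero, and the one with $a=0$ is $k\Vect$. By Corollary \ref{cor:invertible}, $\cZ$ is invertible if and only if $L\cap L'=0$.

Finally, a fiber functor is a $\bfC$-module structure on $n\Vect$. Any module whose underlying category $V$ is invertible yields one after tensoring with $V^{-1}$.
\end{proof}

\subsection{Symmetry-Enforced Gaplessness in (3+1)d}

Let $n=3$, so that $k=1$ and $m=3$. We regard $\SVect$ as an $\cE$-algebra by identifying it with $\widetilde\cE$ or with $\widetilde\cE\boxtimes\SVect$, as appropriate. The group $G$ acts on this algebra, and is its group of isomorphism classes of automorphisms. So $G$ acts on $\cX_\SVect$, and on the space $\Lambda$ of its $2$-reduced objects.

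Write $\rW=\rW(\SVect)$. The homotopy groups $\pi_0,\dots,\pi_4$ of $\rW_4$ are $\sW$, $0$, $\Z/2$, $\Z/2$, $\bC^\times$, and the last three are linked by the $k$-invariants $\mathrm{Sq}^2$ and $(-1)^{\mathrm{Sq}^2}$. See \cite{Dec} and \cite[\S\S2.3, 4.4]{DY}. The group $\sW$ acts on $\pi_0\Lambda$ by tensoring.

\begin{lem}\label{lem:Lambda}
The set $\pi_0\Lambda$ is a principal $\sW$-bundle over the set of subgroups $M=M^\perp$ of $A$. Each component of $\Lambda$ is a simply connected $4$-type, with $\pi_2$ and $\pi_3$ finite and $\pi_4=\bC^\times$.
\end{lem}
\begin{proof}
We first check that $\tW^5(\rB^3M)=0$, and that a class $s\in\tW^6(\rB^3M)$ is determined by $b_s$; compare \cite{JFY2}. The smash product of two spaces of the form $\rB^3M$ is $5$-connected, and its contribution in degree six is detected by $b_s$. So it suffices to show that both groups vanish for $M$ cyclic of prime power order.

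For odd order, the relevant cohomology groups are zero. For even order, the mod $2$ cohomology in degrees $3$, $4$, $5$ is spanned by the fundamental class $\iota$, its higher Bockstein $\iota'$, and $\mathrm{Sq}^2\iota$. The $\bC^\times$-cohomology in degrees $5$ and $6$ is $\Z/2$, generated by $(-1)^{\mathrm{Sq}^2\iota}$ and $(-1)^{\mathrm{Sq}^2\iota'}$ respectively. The differentials $\mathrm{Sq}^2$ and $(-1)^{\mathrm{Sq}^2}$, applied to $\iota$ and $\iota'$, therefore cancel all terms of total degrees $5$ and $6$.

It follows that the fiber of $\Lag\to\Met$ over $(A,s)$ is $\coprod_{M=M^\perp}\rB^2\widehat M$. Proposition \ref{prop:lagrangian} then gives a fiber sequence
\[\Lambda\longrightarrow\coprod_{M=M^\perp}\rB^2\widehat M\longrightarrow\rW_5.\]
The lemma follows once we know that $\rW_5$ is connected. Let $U\in\rW_5$. Apply Proposition \ref{prop:ungauge}(2) to a simple object of $U$, and base change along a fiber functor to $\SVect$. This produces a $2$-reduced object of $U$. The metric group of $U$ is zero, so Proposition \ref{prop:lagrangian} shows that $U\simeq\one$.
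\end{proof}

Every symmetric automorphism of $\SVect$ is isomorphic to the identity, so the actions of $G$ and $\sW$ on $\pi_0\Lambda$ commute. The stabilizer of $M$ therefore acts on the fiber over $M$ through a homomorphism to $\sW$, which we call $w_M$. The stabilizer of any point of this fiber is $\ker w_M$.

\begin{proof}[Proof of Theorem \ref{thm:D}]
Let $y$ be a gapped phase. By Deligne's theorem, $\cE\to\SVect$ extends to $\cF'$. The base change of $\tilde y$ along this extension is a point of $\Lambda$ whose component is fixed by $H'$. So the image of $H'$ lies in some $\ker w_M$, and Theorem \ref{thm:C} gives the lower bound on the number of vacua.

Conversely, fix $M$, and let $\Lambda_0$ be a component of $\Lambda$ over it. Let $H'$ be a finite group that surjects onto $\ker w_M$. By Lemma \ref{lem:Lambda}, the obstructions to a homotopy fixed point for $H'$ on $\Lambda_0$ lie successively in $\mathrm H^{i+1}(\rB H';\pi_i\Lambda_0)$, for $i=2,3,4$.

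As in the symmetry extension method \cite{WWW,Tac}, each obstruction vanishes after pulling back along a further surjection of finite groups. Indeed, $H'$ is a quotient of a free profinite group. The latter has no continuous cohomology with finite coefficients in degrees at least two \cite[Chapter I]{Ser}, so the class already vanishes on some finite quotient. Classes with coefficients in $\bC^\times$ come from a finite group of roots of unity, so this covers $i=4$ too.

After three such steps, we obtain a finite group $H'$ with image $\ker w_M$, and a homotopy fixed point in $\Lambda_0$. This is a $2$-reduced object of $\cX_{\cF'}$, where $\cF'=\SVect^{hH'}$ has group $H'$. By Proposition \ref{prop:ungauge}(2) it defines a gapped phase, which has $|H\backslash G/\ker w_M|$ vacua by Theorem \ref{thm:C}.
\end{proof}

\appendix

\section{Splitting Symmetric Fusion Categories}

The following result is needed only for Theorem \ref{thm:B}. The idea of proving it with an algebraic closure is due to Johnson-Freyd and Reutter \cite{JFR}.

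\begin{prop}\label{prop:split}
Let $\cE\to\cF$ be a map of fusion bases of level $k$. There are a fusion base $\cK$ of level $k$ and a map $Y\to X$ of connected $\pi$-finite $k$-types such that $\cE\boxtimes\cK\to\cF\boxtimes\cK$ is equivalent over $\cK$ to $\cK^X\to\cK^Y$.
\end{prop}
\begin{proof}
We first construct an ind-object $\oK$ of fusion bases of level $k$ with the following property: every map $\cK\to\oK$ from a fusion base extends along every map $\cK\to\cK'$ to a nonzero base. Suppose that we are given an ind-object $(\cK^{(i)})$ and one such extension problem. By (S3), a tensor product of nonzero objects in a fusion category is nonzero. So the bases $\cK^{(i)}\boxtimes_\cK\cK'$ are nonempty finite products of fusion bases. A cofiltered limit of nonempty finite sets is nonempty, so we can choose compatible factors. These form an ind-object that solves the problem. The small object argument now produces $\oK$. By Deligne's theorem, $\oK_1=\SVect$.

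Let $A$ be a finite abelian group, let $0\leq j\leq k$, and let $s:A\to\rW_{j+1}(\cK)$ be an $E_\infty$-map. Deloop it to $\rB^{k-j}A\to\rW_{k+1}(\cK)$, and let $\cK'$ be the colimit. This is a base by \eqref{eq:Thom}, and $s$ is null over it by its universal property. It is nonzero: this is clear for $j=k$, and for $j<k$ it holds because $\Fun(\rB^{k-j}A,\cK_{k+1})$ is connected. Hence $s$ becomes null over $\oK$. Since $\Omega\rW_{j+1}=\rW_j$ and $\rW_0=\bC^\times$, we conclude that
\begin{equation}\label{eq:Kummer}
\Map_{E_\infty}(A,\rW_j(\oK))\simeq\rB^j\widehat A\qquad\text{for }j\leq k+1.
\end{equation}

We claim that $X=\Map(\cE,\oK)$ is a connected $\pi$-finite $k$-type, and that evaluation $\cE\boxtimes\oK\to\oK^X$ is an equivalence. We prove this for $\cE=\Sigma^{k-j}\cE_j$, by induction on $j$. For $j=1$, it is Deligne's theorem together with Lemma \ref{lem:affine}.

Let $j\geq2$, and assume the claim for $\cE'=\Sigma^{k-j+1}\cE_{j-1}$, with space $X'$. Each point $p:\cE'\to\oK$ of $X'$ factors through $\widetilde\cE'$, over which $\cE_j$ is a twisted group algebra of some $A$ by Proposition \ref{prop:grouplike}. By \eqref{eq:Kummer}, the twist is trivial over $\oK$, so
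\[\cE\boxtimes_{\cE',p}\oK\simeq\Sigma^{k-j}(j\Vect[A])\boxtimes\oK.\]
By \eqref{eq:Kummer} again, the fiber of $X\to X'$ over $p$ is $\rB^j\widehat A$. Thus $X$ is a connected $\pi$-finite $j$-type. Decomposing by characters gives $j\Vect[A]\simeq\Fun(\rB^j\widehat A,j\Vect)$. By Lemma \ref{lem:affine}, the evaluation map is a map of $X'$-indexed families of algebras, and it is an equivalence on each fiber. This proves the claim.

The claim is natural in $\cE$. The equivalences for $\cE$ and $\cF$, and the homotopy relating them, are defined at some stage $\cK$ of $\oK$.
\end{proof}

\end{document}
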